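\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Mc}{\overline{M}}
\newcommand{\Ms}{\overline{\mathcal M}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\pt}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Hyperbolicity of the moduli space of stable curves]{Higher direct images and the Green-Griffiths-Lang conjecture for the moduli space of curves}
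\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{higher direct images, Kodaira-Spencer maps of higher order, moduli of stable curves, Kobayashi hyperbolicity, Weil-Petersson volumes}
\subjclass[2020]{32Q45, 14H10, 32G20}

\begin{abstract}
We prove the conjectures of Green-Griffiths and Lang for the coarse moduli space of stable curves of large genus, without level structure. This variety is Kobayashi hyperbolic modulo a proper algebraic subset, and every subvariety not contained in that subset is of general type. The proof applies Griffiths' curvature formula to the exponential of the Kodaira-Spencer class. The poles of this class are compensated by a modular form that vanishes to high order along the boundary and along all loci of curves with automorphisms.
\end{abstract}

\maketitle

\section{Introduction}
Hyperbolicity of the base of a holomorphic family can often be read off from the curvature of direct image sheaves. The Kodaira-Spencer maps of higher order take values in twisted Hodge sheaves $R^qf_*\Omega^p_{\mathcal X/S}(\cE)$. They were used for this purpose by Schumacher \cite{Sch12}, To and Yeung \cite{TY15}, and Berndtsson, P\u{a}un and Wang \cite{BPW22}. Choi and Schumacher computed the curvature of these sheaves in general in \cite{CS24}. All of this concerns families without singular fibers.

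The projective variety $\Mc_g$ of stable curves is of general type for $g\ge24$ by Harris-Mumford \cite{HM82} and Eisenbud-Harris \cite{EH87}. The conjectures of Green-Griffiths \cite{GG80} and Lang \cite{Lan86} therefore predict a proper algebraic subset that contains all entire curves and all subvarieties not of general type, and modulo which $\Mc_g$ is Kobayashi hyperbolic. As far as we know, this has not been established for any genus. A curve in $\Mc_g$ corresponds to a family with arbitrarily many singular fibers, which need not be semistable.

For compactified locally symmetric spaces, Nadel \cite{Nad89} multiplied the invariant metric by the norm of a cusp form. His results, and those of Rousseau \cite{Rou16} and Brunebarbe \cite{Bru20}, require a high level structure. Quotient singularities were treated in a similar way by Rousseau and Touzet for Hilbert modular varieties \cite{RT18}, and by Cadorel, Rousseau and Taji \cite{CRT19}. Applied to the Siegel metric on $\Mc_g$, this method asks for a divisor of slope less than $2/g$, and there is none \cite{Pan12}.

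Bakker and Grushevsky recently proved that the slope of $\Mc_g$ has order $(\log g)^{-2}$ \cite{BG26}. The slope is used in \cite{Cov26} to bound the genus of curves that cover $\Mc_g$. For semistable families over a \emph{compact} curve, \cite{BG26} can be combined with the known refinement of the Arakelov inequality in which a singular fiber is counted with the rank of its monodromy (cf.\ \cite{JZ02}). This yields the semistable case of the inequality (iii) below.

Our aim is to prove the conjectures in full for large $g$. Besides \cite{BG26} there are two ingredients. The first is a pointwise version of the refined Arakelov inequality. We obtain it by applying Griffiths' curvature formula, written as a special case of the formula of \cite{CS24}, to the Kodaira-Spencer classes of all orders at once. The second is the existence of modular forms that vanish to high order at all stable curves with automorphisms. It follows from a dimension count in the spirit of Tai \cite{Tai82}, based on Weil-Petersson volumes. We do not obtain an explicit bound for the genus or a description of the exceptional set.

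\setcounter{tocdepth}{1}
\tableofcontents

\section{Notation and statement of the results}
Throughout, $g\ge3$ and $n=3g-3$. We write $\Ms_g$ for the stack of stable curves, $\Mc_g$ for its coarse space, and $M_g^\circ$ for the locus of smooth curves without automorphisms. Let $\lambda$ be the Hodge line bundle, $\delta$ the boundary divisor of the stack, and $\kappa=12\lambda-\delta$.

\begin{maintheorem}\label{T:main}
Let $0<\eps<1$. For all $g\ge g_0(\eps)$ there is a proper closed algebraic subset $Z\subset\Mc_g$ with the following properties.
\begin{itemize}
\item[(i)] The Kobayashi pseudodistance of $\Mc_g$ between two distinct points is positive unless both lie in $Z$.
\item[(ii)] Every subvariety of positive dimension not contained in $Z$ is of general type, and its desingularizations have big cotangent bundle.
\item[(iii)] If $B$ is a smooth projective curve of genus $b$ and $B\to\Mc_g$ is a nonconstant map whose image is not contained in $Z$, then
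\[
(2-\eps)\,\lambda\cdot B\le g\,(2b-2).
\]
\end{itemize}
\end{maintheorem}

\begin{corollary*}
For large $g$ and every $l\ge0$, the nonconstant entire curves in $\Mc_{g,l}$ lie in one proper algebraic subset. In particular, the rational and elliptic curves in $\Mc_g$ are not Zariski dense.
\end{corollary*}

Let $\gamma$ be an automorphism of a stable curve $C$. For an irreducible component $X$ put $\chi(X)=\deg(\omega_C|_X)\ge1$. We call $X$ \emph{fixed} if $\gamma$ is the identity on $X$, and \emph{moving} otherwise. Set
\[
r=r(C,\gamma)=\sum_{X\text{ moving}}\chi(X).
\]
A component carries at most $\chi(X)+2$ nodes, so at most $3r$ nodes lie on moving components.

Choose coordinates $y_1,\dots,y_n$ on the Kuranishi space of $C$ with $y_i\circ\gamma=\exp(2\pi\sqrt{-1}\,w_i)\,y_i$ and $0\le w_i<1$. We give $y_i$ the \emph{weight} $w_i$. For a local section $\sigma$ of a line bundle, $v_\gamma(\sigma)$ is the least weight of a monomial in its Taylor series. An eigenfunction with the same eigenvalue as $y_i$ has $v_\gamma\ge w_i$, so $v_\gamma$ does not depend on the coordinates.

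\begin{maintheorem}\label{T:sectors}
Let $K>0$. For all $g\ge g_1(K)$, some positive power $\kappa^k$ has a nonzero section $\sigma$ on $\Ms_g$ such that
\begin{equation}\label{E:orb}
v_\gamma(\sigma)\ge K\,r(C,\gamma)\,k\qquad\text{for all pairs }(C,\gamma).
\end{equation}
\end{maintheorem}

Main Theorem~\ref{T:sectors} does not depend on \cite{BG26}.

\section{Preliminaries}

\subsection{Pointed stable curves}\label{SS:pointed}
We use the following facts from \cite{ACG11}. Let $f$ be the universal curve over $\Ms_{h,l}$, and let $\omega_{\log}$ be its relative dualizing sheaf twisted by the marked points. The class $\kappa=f_*(c_1(\omega_{\log})^2)$ is ample, while $\omega_{\log}$ and the cotangent line classes $\psi_i$ are nef. The cotangent bundle of $\Ms_{h,l}$ maps to $f_*\omega_{\log}^2$, injectively at smooth curves.

The class $\kappa$ is additive under gluing. The conormal bundle of a gluing map is the sum, over the new nodes, of the tensor products of the two cotangent lines. If $\pi$ forgets the last of $l+1$ points, then $\kappa-\pi^*\kappa=\psi_{l+1}$, and $\psi_i-\pi^*\psi_i$ is a boundary divisor. Hence, for a generically smooth family over a projective curve, marking more points does not decrease the degrees of $\kappa$ and $\psi_i$.

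For a vector bundle on a smooth projective curve, $\mu_{\max}$ denotes the largest slope of a subbundle. It is additive under tensor products. It also equals the supremum of the degrees of line subbundles on finite covers, divided by the degree of the cover.

\begin{lemma}\label{L:slope}
Let $B\to\Ms_{h,l}$ be a smooth projective curve that meets the interior. Then
\[
\mu_{\max}\big(\Omega^1_{\Ms_{h,l}}|_B\big)\le\frac{2\,\kappa\cdot B}{2h-2+l}.
\]
\end{lemma}

\begin{proof}
A line subbundle $L$ injects into $f_*\omega_{\log}^2$. So $2\omega_{\log}-f^*L$ is effective on the total space, which is irreducible. Intersecting with the nef class $\omega_{\log}$ gives $(2h-2+l)\deg L\le2\kappa\cdot B$. The same holds on every finite cover of $B$.
\end{proof}

\subsection{The Hodge bundle}\label{SS:Hodge}
For a tangent vector $v$ to the base of a family of smooth curves, let $\theta(v):H^{1,0}\to H^{0,1}$ be the cup product with the Kodaira-Spencer class. It is a symmetric bilinear form on $H^{1,0}$, and we put $\norm{\theta}^2=\operatorname{tr}\theta^*\theta$. The hermitian form $\norm{\theta(v)}^2$ is the curvature of the Hodge metric on $\lambda$. By the local Torelli theorem it is positive definite on $M_g^\circ$.

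On the Kuranishi space of a stable curve, $\theta$ extends as the multiplication map
\[
\Sym^2f_*\omega\longrightarrow f_*\omega^2=\Omega^1(\log\delta),
\]
up to a constant factor. Its residue along the branch of $\delta$ belonging to a node is the square of the residue at that node, and so has rank at most one. In a holomorphic frame of $f_*\omega$ the Hodge metric is bounded from below and grows at most logarithmically. Consequently, on any manifold that maps to $\Mc_g$ and meets $M_g^\circ$, the curvature of $\lambda$ is a positive current without mass on proper analytic subsets.

\subsection{Weil-Petersson volumes}
By \cite{Mir07} the volume polynomials are
\[
V_{h,l}(L)=\int_{\Ms_{h,l}}\exp\Big(2\pi^2\kappa+\tfrac12\sum L_i^2\psi_i\Big),\qquad V_{h,l}=V_{h,l}(0).
\]
Put $\Phi(m)=m!\,m^{-3/2}$ and $\chi=2h-2+l$. There is an absolute constant $c$ such that
\begin{equation}\label{E:WP}
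V_{h,l}(L)\le\exp\Big(\tfrac12\sum L_i\Big)V_{h,l},\qquad
V_{h,l}\le c\,(4\pi^2)^{\chi}\Phi(\chi),
\end{equation}
\begin{equation}\label{E:WPlow}
V_{g,0}\ge c^{-1}(4\pi^2)^{2g-2}\Phi(2g-2).
\end{equation}
The first inequality is in \cite[Lemma~3.2]{Mir13}. So is $V_{h-1,l+4}\le V_{h,l+2}$, which reduces the second one to $l\le3$. For fixed $l$, the quotient $V_{h,l}/((4\pi^2)^\chi\Phi(\chi))$ has a positive limit as $h\to\infty$ by \cite{MZ15}.

\subsection{Slope and general type}
We quote two theorems.

\begin{theorem}[\cite{BG26}]\label{T:BG}
The slope of the effective cone of $\Ms_g$ tends to zero. That is, for every $K>0$ and all large $g$, some positive power $\lambda^k$ has a nonzero section that vanishes to order at least $Kk$ along $\delta$.
\end{theorem}

\begin{theorem}[\cite{CP19}]\label{T:CP}
If some tensor power of the cotangent bundle of a projective manifold contains a big line bundle, then the manifold is of general type.
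\end{theorem}

\section{Computation of the curvature}
Let $f:\cJ\to S$ be the family of Jacobians of a family of smooth curves over a connected manifold. The principal polarization gives a closed $(1,1)$-form on $\cJ$ that restricts to flat metrics of volume one. The distinguished Kodaira-Spencer form $A=A(v)$ is translation invariant. In unitary linear coordinates on a fiber,
\[
A=\sum\theta_{ij}\,\pt_i\otimes d\ol z_j ,
\]
where $(\theta_{ij})$ is the symmetric matrix of $\theta(v)$. The coordinates can be chosen so that this matrix is diagonal with entries $\sqrt{x_i}$, where $x_1\ge\dots\ge x_g\ge0$ are the eigenvalues of $\theta^*\theta$.

The Kodaira-Spencer class of order $q$ is
\[
\frac{A^q}{q!}=\sum_{|I|=q}\pm\sqrt{x_I}\;\pt_I\otimes d\ol z_I,\qquad x_I=\prod_{i\in I}x_i .
\]
It depends holomorphically on $v$ and lies in
\[
\cV^q=R^qf_*\Lambda^qT_{\cJ/S}=R^qf_*\Omega^{g-q}_{\cJ/S}(K_{\cJ/S}^{-1}).
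\]
Its squared norm is the elementary symmetric function $E_q=\sum_{|I|=q}x_I$. Thus $\exp A\in\bigoplus_q\cV^q$ has squared norm $\det(1+\theta^*\theta)$.

The twisting bundle $K_{\cJ/S}^{-1}=f^*\lambda^{-1}$ is flat on the fibers and has no mixed curvature terms. Products of invariant forms are harmonic. The formula for fiberwise flat bundles \cite[Theorem~11.2]{CS24} therefore reads
\begin{equation}\label{E:CS}
R(v,\ol v,\psi,\ol\psi)=-\norm{\theta}^2\norm{\psi}^2+\norm{A\cup\psi}^2-\norm{\ol A\cup\psi}^2 .
\end{equation}
On $\cV^q$ the operator $A\cup$ is, up to sign, exterior multiplication by $A$, and $\ol A\cup$ is its adjoint.

\begin{lemma}\label{L:curv}
We have $R(v,\ol v,\psi,\ol\psi)=-\langle\mathcal N\psi,\psi\rangle$, where $\mathcal N$ is the derivation that acts on the $\pt_i$ and on the $d\ol z_i$ by the matrix $\theta\theta^*$.
\end{lemma}

\begin{proof}
Take $\theta$ diagonal. Let $L_i$ be multiplication by $\pt_i\otimes d\ol z_i$, and let $\nu_i$ count the occurrences of the index $i$ in a monomial $\pt_I\otimes d\ol z_J$. Then $L_i^*L_i$ and $L_iL_i^*$ are the projections onto $\{\nu_i=0\}$ and $\{\nu_i=2\}$. So $[L_i^*,L_i]=1-\nu_i$, while $[L_i^*,L_j]=0$ for $i\ne j$. The last two terms of \eqref{E:CS} add up to $\sum x_i\langle(1-\nu_i)\psi,\psi\rangle$, and $\mathcal N=\sum x_i\nu_i$.
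\end{proof}

This agrees with Griffiths' formula for $\Lambda^qH^{0,1}\otimes\Lambda^qH^{0,1}$.

\begin{proposition}\label{P:Levi}
\begin{itemize}
\item[(a)] If $S$ is a curve with coordinate $s$ and $\theta=\theta(\pt_s)$, then
\[
\pt_s\pt_{\ol s}\log\det(1+\theta^*\theta)\ge2\norm{\theta}^2-2g .
\]
\item[(b)] Let $\rho\ge1$ be the largest rank of $\theta(v)$ for $v\in TS$, and regard $E_\rho$ as a function on the total space $TS$. Where $E_\rho>0$, the Levi form of $\log E_\rho$ on a vector with projection $w$ to $S$ is at least $\norm{\theta(w)}^2$. If $\dim S=1$, it is at least $2\norm{\theta(w)}^2$.
\end{itemize}
\end{proposition}

\begin{proof}
For a holomorphic section $\psi$, the Levi form of $\log\norm{\psi}^2$ is at least $-R(w,\ol w,\psi,\ol\psi)/\norm{\psi}^2$. For $\psi=\exp A$, Lemma~\ref{L:curv} evaluates this as
\[
\frac{2\sum_Ix_I\sum_{i\in I}x_i}{\prod_i(1+x_i)}=2\sum_i\frac{x_i^2}{1+x_i}\ge2\sum_i(x_i-1),
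\]
which proves (a).

For (b) take $\psi=A(v)^\rho/\rho!$ and diagonalize $\theta(v)$. Then $\psi$ is a multiple of $\pt_I\otimes d\ol z_I$ with $I=\{1,\dots,\rho\}$, and the lower bound is
\[
2\sum_{i\le\rho}\sum_j|\theta(w)_{ij}|^2 .
\]
The minors of size $\rho+1$ of $\theta(v)+t\theta(w)$ vanish identically. Their derivatives at $t=0$ give $\theta(w)_{ij}=0$ for $i,j>\rho$. By symmetry of $\theta(w)$, the bound is at least $\norm{\theta(w)}^2$. If $w$ is a multiple of $v$, it equals $2\norm{\theta(w)}^2$.
\end{proof}

\section{Degenerations}
Let $h$ be a holomorphic map from a small polydisc with coordinates $(s,s')$ to $\Mc_g$ that sends $\{s\ne0\}$ to $M_g^\circ$. The parameters $s'$ may be absent. Near $C=h(0)$ the space $\Mc_g$ is the quotient of the Kuranishi space by $\Aut(C)$, and the action is free over $M_g^\circ$. Let $\gamma\in\Aut(C)$ be the monodromy around $s=0$, and let $m$ be its order. After the substitution $s=\tau^m$, the map has a holomorphic lift $\tilde h$ to the Kuranishi space with
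\[
\tilde h\big(\exp(2\pi\sqrt{-1}/m)\,\tau,s'\big)=\gamma\,\tilde h(\tau,s').
\]
In particular
\begin{equation}\label{E:arc}
y_i\circ\tilde h=O(|s|^{w_i}).
\end{equation}
The equation of $\delta$ pulls back to a unit times $\tau^{m\mu}$, with a rational number $\mu\ge0$. Put $r=r(C,\gamma)$. If $r=\mu=0$, the family extends smoothly across $s=0$.

A priori $\exp A$ could have a pole of order $g$. The next bound does not involve the genus.

\begin{proposition}\label{P:pole}
For tangent vectors $v$ of bounded euclidean length,
\[
\det\big(1+\theta(v)^*\theta(v)\big)=O\big(|s|^{-2(7r+\mu)}\big).
\]
\end{proposition}

\begin{proof}
If both branches of a node lie on fixed components, its smoothing parameter can be taken $\gamma$-invariant, so the node contributes at least $1$ to $\mu$. Hence $C$ has at most $3r+\mu$ nodes.

The image of $\gamma^*-1$ on $H^0(C,\omega_C)$ consists of forms that vanish on the fixed components. Its dimension is at most $\sum_{X\text{ moving}}(\chi(X)+1)\le2r$. So $f_*\omega$ has a frame of eigensections of $\gamma$ in which at most $2r$ members are not invariant.

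Consider the matrix of $\tilde h^*\theta$ in this frame. Its entries are $1$-forms with logarithmic poles along $\tau=0$, so their values on $v$ are $O(|s|^{-1})$. An entry that belongs to two invariant sections is invariant under the rotation of $\tau$. It therefore equals $b_{ij}(s')\,ds/s$ plus a holomorphic form in $(s,s')$. By Section~\ref{SS:Hodge}, the rank of $(b_{ij})$ is at most the number of nodes. The other entries fill at most $2r$ rows and $2r$ columns.

Thus the matrix of $\theta(v)$ is a bounded matrix plus a matrix of rank at most $7r+\mu$. The passage to a unitary frame is given by a bounded matrix, because the Hodge metric is bounded from below. It follows that $x_i=O(|s|^{-2})$ for all $i$, and $x_i=O(1)$ for $i>7r+\mu$.
\end{proof}

\begin{definition}
A nonzero section $\sigma$ of $\lambda^k$ on $\Ms_g$ has \emph{order $K$} if it vanishes to order at least $Kk$ along $\delta$ and satisfies \eqref{E:orb}.
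\end{definition}

\begin{corollary}\label{C:pole}
Suppose that $\sigma$ has order $K>8/\eps$ and that $(r,\mu)\ne(0,0)$. Then $\norm{\sigma}^{2\eps/k}\det(1+\theta(v)^*\theta(v))$ tends to zero as $s\to0$, uniformly for bounded $v$.
\end{corollary}

\begin{proof}
By \eqref{E:arc} and the definition of $\mu$, the Hodge norm $\norm{\sigma}$ is $O(|s|^{Kk\max(r,\mu)})$ up to logarithmic factors. On the other hand $7r+\mu\le8\max(r,\mu)$.
\end{proof}

\section{Auxiliary estimates}
The first lemma is a simple form of the Le Potier-Simpson estimate (cf.\ \cite[Section~3.3]{HL10}).

\begin{lemma}\label{L:h0}
Let $F$ be a smooth connected proper Deligne-Mumford stack of dimension $d$, and let $Q$ be a projective variety of dimension $d$ with an ample $\mathbb Q$-class $H$. Let $\varphi:F^\circ\to Q$ be a dominant map from a dense open substack, and let $\deg\varphi$ be the number of points of a general fiber. Suppose that a vector bundle $\cE$ on $F$ satisfies $\mu_{\max}(\cE|_B)\le k\,H\cdot B$ for all smooth projective curves $B\to F$ that meet $F^\circ$. Then
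\[
h^0(F,\cE)\le\rk\cE\cdot\deg\varphi\cdot\frac{H^d}{d!}\,(k+k_0)^d,
\]
where $k_0$ does not depend on $\cE$ or $k$.
\end{lemma}

\begin{proof}
The case $d=0$ is clear. After a resolution of indeterminacies, $\varphi$ is defined on $F$. Let $aH$ be very ample. General members of $|aH|$ cut out a flag $F=F_0\supset\dots\supset F_d$ of smooth substacks that meet $F^\circ$. They are connected, except for $F_d$, which consists of $a^dH^d\deg\varphi$ points.

Given a nonzero section, divide it by the highest possible power $j_1$ of the equation of $F_1$, restrict to $F_1$, and continue. The last division gives a section of $\cE(-a(j_1+\dots+j_d)H)$ on the curve $F_{d-1}$ that is not identically zero on $F_d$. The slope bound, applied to a curve covering $F_{d-1}$, gives $a\sum j_i\le k$.

The lexicographic order on $(j_1,\dots,j_d)$ thus filters $H^0(F,\cE)$ in at most $(k/a+d)^d/d!$ steps. Each step has dimension at most $\rk\cE\cdot a^dH^d\deg\varphi$.
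\end{proof}

A \emph{weighted graph} is a connected graph $\Gamma$, with loops and multiple edges allowed, together with integers $m_v\ge1$ at the vertices such that the valences satisfy $n_v\le m_v+2$. Let $q$ be the number of vertices. Automorphisms act on vertices and half-edges and preserve the weights. Sums like the following occur for a bounded number of edges in \cite{Mir13,MP19}.

\begin{lemma}\label{L:graphs}
For every $a>0$ there is a constant $c$ such that for all $N\ge1$
\[
\sum_{\Gamma:\ \sum m_v=N}\frac{a^q}{|\Aut\Gamma|}\prod_v\Phi(m_v)\le c\,\Phi(N).
\]
The graphs with $q\ge2$ contribute at most $c\,N^{-1/8}\Phi(N)$.
\end{lemma}

\begin{proof}
Label the vertices and half-edges and count the pairings. With $2u=\sum n_v$, the graphs with $q$ vertices contribute at most
\[
\frac{a^q}{q!}\sum_{(m_v)}\prod_v\Phi(m_v)\sum_{(n_v)}\frac{(2u-1)!!}{\prod_v n_v!}.
\]
For $q=1$ the inner sum is at most $\sum_u1/(2^uu!)<2$.

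Let $q=p+1\ge2$. At the cost of a factor $q$ we assume that $m_1$ is the largest weight. Put $t=N-m_1\ge p$ and $\mathcal B=N!/\prod m_v!$. Multinomial coefficients increase in each entry, so
\[
\frac{(2u)!}{\prod_vn_v!}\le4^u\frac{(t+2p)!}{\prod_{v\ge2}(m_v+2)!}\le4^u(3t)^{2p}\mathcal B .
\]
Since $(2u-1)!!\le\sqrt{(2u)!}$, the inner sum is at most
\[
(3t)^p\,\mathcal B^{1/2}\Big(\sum_{j\ge0}\frac{2^{j/2}}{\sqrt{j!}}\Big)^q .
\]
From $m_1\ge N/q$ we get $\prod\Phi(m_v)\le q^{3/2}\Phi(N)\,\mathcal B^{-1}\prod_{v\ge2}m_v^{-3/2}$.

There are two lower bounds for $\mathcal B$:
\[
\mathcal B=\prod_{v\ge2}\binom{m_1+\dots+m_v}{m_v}\ge2^t,\qquad
\mathcal B\ge\frac{N!}{(N-p)!}\ge\Big(\frac N3\Big)^p .
\]
The second uses $i!\,j!\le(i+j-1)!$ for $i,j\ge1$. As $t\le N$, they give
\[
t^p\,\mathcal B^{-1/2}\le t^p\,2^{-t/4}(3/N)^{p/4}\le3^p\,2^{-t/4}\,t^{7p/8}N^{-1/8}.
\]
The series $\sum m^{-3/2}$ converges. Hence, for some $c'=c'(a)$, the graphs with $q\ge2$ contribute at most
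\[
N^{-1/8}\Phi(N)\sum_{t\ge1}2^{-t/4}\sum_{p\ge1}\frac{(c't^{7/8})^p}{p!},
\]
and the double series is finite.
\end{proof}

\section{Vanishing along the loci of curves with automorphisms}
In this section we prove Main Theorem~\ref{T:sectors} by bounding the number of linear conditions in \eqref{E:orb}. The letter $c$ denotes constants that depend only on $K$ and may change from line to line.

\subsection{Setup}
The pairs $(C,\gamma)$ with $\gamma\ne\mathrm{id}$ form a smooth proper stack. Its finitely many connected components are the \emph{twisted sectors}. Locally, a sector $F$ is the fixed locus of $\gamma$ in the Kuranishi space. Let $d=\dim F$.

Call a node \emph{persistent} if its stabilizer in $\langle\gamma\rangle$ acts nontrivially on its smoothing parameter. These are the nodes that survive along $F$; the general member of $F$ has no others. A persistent node lies on a moving component. Any other node joins two fixed or two moving components, possibly equal. It follows that $r$ is constant on $F$. Separating the persistent nodes gives a family of possibly disconnected pointed stable curves over $F$, whose connected components we call \emph{pieces}.

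Let $(C,\gamma)$ be general in $F$, so that the pieces are smooth. For a $\gamma$-orbit $v$ of pieces, let $C_v$ be their disjoint union, let $r_v=\sum_{X\in v}\chi(X)$, and let $o_v$ be the order of $\gamma$ on $C_v$. We call $v$ moving if $o_v>1$, and fixed otherwise. Then $r=\sum_{v\text{ moving}}r_v$.

The quotient $D_v=C_v/\langle\gamma\rangle$ is a smooth connected curve, of genus $h_v$ say. A point $P\in D_v$ is \emph{special} if it is a branch point or lies under a node. Its ramification index is denoted by $\iota_P$.

Let $e$ be an orbit of nodes, and $j_e$ its cardinality. The branches of these nodes lie over special points $P$ and $P'$, which coincide exactly when a power of $\gamma$ exchanges the branches. The orbits with $P\ne P'$ are the edges of a connected graph $\Gamma$ with vertices $v$. Let $n_v$ be the valence of $v$, let $b_v$ be the number of remaining special points of $D_v$, and put $l_v=n_v+b_v$.

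The number $r_v/o_v$ is minus the Euler characteristic of a hyperbolic orbifold. The Riemann-Hurwitz formula and the Hurwitz bound give
\begin{equation}\label{E:RH}
2h_v-2+n_v+\frac{b_v}2\le\frac{r_v}{o_v}\le2h_v-2+l_v,\qquad\frac{r_v}{o_v}\ge\frac1{42}.
\end{equation}
In particular $D_v$ is stable when its special points are marked. There are at most $3r$ nodes, and a fixed vertex has no branch points. So
\begin{equation}\label{E:small}
4h_v+l_v\le170\,\frac{r_v}{o_v},\qquad\sum_ej_e\le3r,\qquad\sum_P\iota_P\le cr .
\end{equation}
Moreover $\Gamma$ has $q\le3r+1$ vertices.

\subsection{The linear conditions}
By Section~\ref{SS:pointed}, the cotangent bundle of $\Ms_g$ along $F$ is an equivariant extension. The subbundle is a sum of line bundles, one for each persistent node. The quotient is the sum of the cotangent bundles of the moduli spaces of the pieces.

The conormal bundle of $F$ is the part of nonzero weight. Its associated graded bundle splits locally into bundles $N_{i,w}$, where $i$ is an orbit of persistent nodes or of moving pieces, and $w\in(0,1)$ is a weight. There are at most $4r$ such orbits, and $n-d\le5r$.

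Filter the quotient of the structure sheaf by the ideal $\{v_\gamma\ge Krk\}$ by the powers of the ideal of $F$. After a refinement, the graded pieces are sums of the bundles
\begin{equation}\label{E:Sa}
\bigotimes_{i,w}\Sym^{a_{i,w}}N_{i,w},\qquad\sum_{i,w}w\,a_{i,w}<Krk .
\end{equation}
We group them according to the integers $\beta_i=\lceil k^{-1}\sum_ww\,a_{i,w}\rceil\ge0$, which satisfy
\begin{equation}\label{E:budget}
\sum_i\beta_i\le(K+4)r .
\end{equation}
For fixed $v$ put $\beta_v=0$.

The orbits may be permuted by the monodromy of $F$. We therefore pass to the finite \'etale cover of $F$ that parametrizes the triples $(C,\gamma,\beta)$ satisfying \eqref{E:budget}. On a connected component $F_\beta$ of this cover, let $\cE_\beta$ be the tensor product of $\kappa^k$ with the sum of the bundles \eqref{E:Sa} that belong to $\beta$. The direct images of the $\cE_\beta$ add up to the whole graded bundle on $F$, twisted by $\kappa^k$. Hence \eqref{E:orb} defines a subspace of $H^0(\Ms_g,\kappa^k)$ of codimension at most
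\begin{equation}\label{E:codim}
\sum_{F_\beta}h^0(F_\beta,\cE_\beta),
\end{equation}
where the sum extends over the covers of all sectors. The set of the $F_\beta$ is finite and independent of $k$.

\begin{lemma}\label{L:rank}
For large $k$ we have $\rk\cE_\beta\le c^rk^{n-d}$.
\end{lemma}

\begin{proof}
The number of monomials of weight less than $Krk$ in the normal coordinates is asymptotic to
\[
\frac{(Krk)^{n-d}}{(n-d)!}\prod\frac1{w}\le\exp(Kr)\,k^{n-d}\prod\frac1{w},
\]
where the product runs over the nonzero weights, with multiplicity.

The weights belonging to an orbit $v$ are multiples of $1/o_v$. Each eigenspace is the space of sections of a line bundle on $D_v$ whose pull-back is contained in $\omega_{\log}^2$. Its dimension is thus at most $2r_v/o_v+1\le44\,r_v/o_v$. So $v$ contributes at most $(o_v^{o_v}/o_v!)^{44r_v/o_v}\le\exp(44r_v)$ to the product.

On the smoothing parameter of a node in $e$, the power $\gamma^{j_e}$ acts with order dividing $\iota_P\iota_{P'}$. The weights belonging to $e$ are therefore $(j+\alpha)/j_e$ for $0\le j<j_e$, where $\alpha\in(0,1)$ is a multiple of $1/(\iota_P\iota_{P'})$. So $e$ contributes at most
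\[
\iota_P\iota_{P'}\,\frac{j_e^{j_e}}{(j_e-1)!}\le\exp(\iota_P+\iota_{P'}+2j_e).
\]
Now use \eqref{E:small}.
\end{proof}

\subsection{Slopes and volumes}
The \emph{type} of $F_\beta$ is the graph $\Gamma$ with $b_v$ legs attached at $v$, labeled by $h_v,o_v,r_v,\iota_P,\beta$ and by the set of legs that lie under nodes. Let $G$ be the automorphism group of the type, and put
\[
Q=\Big(\prod_v\Mc_{h_v,l_v}\Big)\Big/G .
\]
The pointed curves $D_v$ define a dominant, generically finite rational map $\varphi$ from $F_\beta$ to $Q$. Denote by $\kappa_v$ and $\psi_P$ the classes on the factors, and set
\[
H=\sum_v\alpha_v\kappa_v+\sum_Pz_P\psi_P,\qquad
\alpha_v=o_v\Big(1+\frac{2o_v\beta_v}{r_v}\Big).
\]
Here $z_P=o_v\,\iota_{P'}\beta_e$ if $P\in D_v$ lies under the orbit $e$, and $z_P=0$ otherwise. The class $H$ is ample and $G$-invariant, so it descends to $Q$.

\begin{lemma}\label{L:H}
For every smooth projective curve $B\to F_\beta$ whose general member has only persistent nodes, $\mu_{\max}(\cE_\beta|_B)\le k\,H\cdot B$.
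\end{lemma}

\begin{proof}
After a finite base change all pieces and points are labeled. We write classes for their degrees on $B$.

Let $X$ be a piece in $v$. It covers $D_v$ with degree $o_v\chi(X)/r_v$. Mark all points of $X$ over special points. The stable model is then an admissible cover of the stable model of $D_v$, and $\omega_{\log}$ pulls back to $\omega_{\log}$. By Section~\ref{SS:pointed}, the classes of the original piece satisfy
\[
\kappa_X\le\frac{o_v\chi(X)}{r_v}\,\kappa_v,\qquad\psi\le\frac{\psi_P}{\iota_P}\quad\text{at a branch over }P .
\]
In particular $\kappa\le\sum_vo_v\kappa_v$.

Consider a bundle \eqref{E:Sa} that belongs to $\beta$. The exponents attached to $v$ add up to at most $ko_v\beta_v$. By Lemma~\ref{L:slope} they contribute at most $2ko_v^2\beta_v\kappa_v/r_v$ to $\mu_{\max}$. The exponents attached to $e$ add up to at most $kj_e\iota_P\iota_{P'}\beta_e$, and they contribute at most
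\[
k\beta_ej_e(\iota_{P'}\psi_P+\iota_P\psi_{P'}).
\]
The fiber over $P\in D_v$ has at most $o_v$ points. Hence $j_e\le o_v$, and $2j_e\le o_v$ if $P=P'$. Adding these contributions gives the claim.
\end{proof}

\begin{proposition}\label{P:type}
For large $k$, the components $F_\beta$ of a given type contribute at most
\[
\frac{k^n}{(2\pi^2)^n}\cdot\frac{c^r}{|G|}\prod_vV_{h_v,l_v}
\]
to \eqref{E:codim}.
\end{proposition}

\begin{proof}
By Lemmas~\ref{L:h0}, \ref{L:rank} and \ref{L:H} it remains to bound $\sum\deg\varphi$ and $H^d/d!$.

Over a point of $Q$, a triple $(C,\gamma,\beta)$ is determined by two sets of data. For each $v$ there is a $\mathbb Z/o_v$-torsor over the complement of the special points in $D_v$. For each edge there is an equivariant bijection between the fibers over $P$ and $P'$. (If $P=P'$, the gluing is unique.) By \eqref{E:small},
\[
\sum\deg\varphi\le\prod_vo_v^{2h_v+l_v}\prod_ej_e\le c^r .
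\]

A general stable curve with unordered marked points has at most $6$ automorphisms. Following a spanning tree of $\Gamma$, we see that a general point of the quotient stack $[\prod\Ms_{h_v,l_v}/G]$ has at most $q\,6^q\le c^r$ automorphisms. Therefore, on $Q$,
\[
\frac{H^d}{d!}\le\frac{c^r}{|G|}\prod_v\Big(\frac{\alpha_v}{2\pi^2}\Big)^{3h_v-3+l_v}V_{h_v,l_v}(L),\qquad L_P=2\pi\sqrt{z_P/\alpha_v}.
\]
For fixed $v$ we have $\alpha_v=1$. For moving $v$, \eqref{E:small} gives $\alpha_v^{3h_v-3+l_v}\le\exp(170\,r_v+340\,\beta_v)$. If $z_P\ne0$, then $L_P\le\pi(\beta_e+\iota_{P'})$, so that $\sum L_P\le cr$ by \eqref{E:small} and \eqref{E:budget}. The proposition follows from the first inequality of \eqref{E:WP} and from $n-d\le5r$.
\end{proof}

\subsection{Proof of Main Theorem~\ref{T:sectors}}
Put $N=2g-2=\sum_vr_v$. The numbers $m_v=\max(1,2h_v-2+n_v)$ make $\Gamma$ a weighted graph. For fixed $v$ we have $m_v=r_v$. For moving $v$, \eqref{E:RH} gives $m_v\le\max(1,r_v/2)$. Hence the defect $D=N-\sum m_v$ satisfies
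\begin{equation}\label{E:defect}
D=\sum_v(r_v-m_v)\ge0,\qquad r\le2D+q .
\end{equation}
If $D=0$, every moving vertex has $r_v=1$, and so $q\ge2$.

For moving $v$, \eqref{E:WP} and \eqref{E:small} give
\[
\frac{V_{h_v,l_v}}{b_v!}\le c^{r_v}\frac{(m_v+b_v)!}{b_v!}\le c^{r_v}\Phi(m_v).
\]
For fixed $v$ we have $b_v=0$ and $V_{h_v,l_v}\le c\,(4\pi^2)^{m_v}\Phi(m_v)$.

Fix the weighted graph $\Gamma$. By the orbit-stabilizer formula, summing over the types above $\Gamma$ with the factor $1/|G|$ is the same as summing over all labelings of $\Gamma$, with ordered legs, with the factor $1/(|\Aut\Gamma|\prod b_v!)$.

We count these labelings. There are at most $4^q$ choices for the genera and the set of moving vertices, and at most $2^{D+q}$ choices for the $r_v$. Once these are made, \eqref{E:RH}, \eqref{E:small} and \eqref{E:budget} leave at most $c^r$ choices for $o_v$, $b_v$, the indices $\iota_P\le o_v$, the legs under nodes, and $\beta$.

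By Proposition~\ref{P:type} and \eqref{E:defect}, the sum \eqref{E:codim} is therefore at most
\[
\frac{k^n(4\pi^2)^N}{(2\pi^2)^n}\sum_{D=0}^{N-1}c^D\sum_{\Gamma:\ \sum m_v=N-D}\frac{c^q}{|\Aut\Gamma|}\prod_v\Phi(m_v),
\]
where only graphs with $q\ge2$ occur for $D=0$. We have $\Phi(N-D)\le(9/N)^D\Phi(N)$, since $N!/(N-D)!\ge(N/3)^D$ and $N/(N-D)\le D+1$. For large $g$, Lemma~\ref{L:graphs} and \eqref{E:WPlow} now bound the codimension by
\[
c\,N^{-1/8}\,\frac{V_{g,0}}{(2\pi^2)^n}\,k^n .
\]
Since $\kappa$ is ample, $h^0(\Ms_g,\kappa^k)$ is asymptotic to $V_{g,0}\,k^n/(2\pi^2)^n$ for sufficiently divisible $k\to\infty$. As soon as $cN^{-1/8}<1$, a nonzero section satisfies \eqref{E:orb}. \qed

\section{Application to hyperbolicity}
We now prove Main Theorem~\ref{T:main}. Let $K=9/\eps$ and let $g$ be large.

Theorem~\ref{T:BG} gives a section $\sigma_1$ of $\lambda^{k_1}$ that vanishes to order $2Kk_1$ along $\delta$. Apply Main Theorem~\ref{T:sectors} with the constant $24K$ and use the inclusion $\kappa\subset\lambda^{12}$. This gives a section $\sigma_2$ of $\lambda^{k_2}$ with $v_\gamma(\sigma_2)\ge2Krk_2$. The product $\sigma=\sigma_1^{k_2}\sigma_2^{k_1}$ is a section of $\lambda^k$ of order $K$, where $k=2k_1k_2$. Its Hodge norm is bounded, because it vanishes on $\delta$, and we normalize so that $\norm{\sigma}\le1$. Put
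\[
Z=\{\sigma=0\}\cup(\Mc_g\setminus M_g^\circ).
\]
Outside $Z$, the Levi form of $k^{-1}\log\norm{\sigma}^2$ is $-\norm{\theta}^2$.

\subsection{The Kobayashi pseudodistance}
Statement (i) follows from a Schwarz lemma.

\begin{theorem}\label{T:Schwarz}
Let $h$ be a holomorphic map from the unit disc to $\Mc_g$, and let $\theta=\theta(\pt_s)$. Outside $h^{-1}(Z)$,
\[
\norm{\sigma}^{2\eps/k}\norm{\theta}^2\le\frac{(2\exp 3)^g}{(1-|s|^2)^2}.
\]
\end{theorem}

\begin{proof}
By M\"obius invariance it suffices to treat $s=0$ with $h(0)\notin Z$. Put
\[
W=\frac1g\log\Big(\norm{\sigma}^{2\eps/k}\det(1+\theta^*\theta)\Big).
\]
By Corollary~\ref{C:pole}, the function $\exp W$ extends continuously to the disc, and it is smooth where it is positive. The inequality of the means gives $\exp W\le1+\norm{\theta}^2/g$. By Proposition~\ref{P:Levi}(a),
\[
\pt_s\pt_{\ol s}W\ge\frac{2-\eps}g\norm{\theta}^2-2\ge\exp W-3 .
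\]
Thus $u=W+3(|s|^2-1)$ satisfies $\pt_s\pt_{\ol s}u\ge\exp u$ where it is finite. The Ahlfors lemma gives $\exp u(0)\le2$. Finally $\norm{\theta}^2\le\det(1+\theta^*\theta)$.
\end{proof}

The left hand side is a hermitian metric on $\Mc_g\setminus Z$. Let $p\notin Z$ and $p'\ne p$, and choose a closed ball around $p$ that avoids $Z$ and $p'$. Every chain of discs from $p$ to $p'$ contains a path inside this ball from $p$ to its boundary. By Theorem~\ref{T:Schwarz}, the Poincar\'e length of the chain is bounded from below. This proves (i).

\subsection{Subvarieties}
Let $Y$ be a connected projective manifold of positive dimension with a generically finite map onto a subvariety not contained in $Z$. Let $Y^\circ$ be the preimage of $M_g^\circ$, and let $\rho$ be the largest rank of $\theta(v)$ on $TY^\circ$. Then $1\le\rho\le g$. On $TY^\circ$ consider
\[
U=\log E_\rho+\frac\eps k\log\norm{\sigma}^2 .
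\]
By Proposition~\ref{P:Levi}(b), $U$ is plurisubharmonic with Levi form at least $(1-\eps)\norm{\theta}^2$. We have $E_\rho\le\det(1+\theta^*\theta)$. So Corollary~\ref{C:pole} shows that $U$ is locally bounded from above over a general point of each divisor in $Y\setminus Y^\circ$. It therefore extends to a plurisubharmonic function on $TY$.

Let $\pi:\mathbb P\to Y$ be the bundle of lines in $TY$, and let $\xi=\mathcal O_{\mathbb P}(1)$. Since $E_\rho$ is homogeneous of degree $2\rho$, the function $U$ defines a singular metric on $\rho\xi$. Its curvature dominates $(1-\eps)$ times the curvature of $\pi^*\lambda$ on a Zariski open set. The same then holds on all of $\mathbb P$, because the latter current has no mass on proper analytic subsets. Hence
\[
\rho\,\xi-(1-\eps)\,\pi^*\lambda\quad\text{is pseudoeffective.}
\]

The class $\lambda$ is big on $Y$ by the Torelli theorem, and $\xi$ is $\pi$-ample. So $\xi+a\pi^*\lambda$ is big for large $a$. Adding a multiple of the pseudoeffective class above shows that $\xi$ is big, that is, $\Omega^1_Y$ is big. Some symmetric power of $\Omega^1_Y$ then contains an ample line bundle, and $Y$ is of general type by Theorem~\ref{T:CP}. This proves (ii).

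If $Y=B$ is a curve, then $\xi=K_B$, and Proposition~\ref{P:Levi}(b) allows us to replace $1-\eps$ by $2-\eps$. Taking degrees gives
\[
0<(2-\eps)\,\lambda\cdot B\le\rho\,(2b-2).
\]
Since $\rho\le g$, this proves (iii). \qed

\subsection{Proof of the corollary}
By (i), the projection to $\Mc_g$ of an entire curve in $\Mc_{g,l}$ lies in $Z$ or is a single point $[C]\notin Z$. In the second case the entire curve lies in the fiber over $[C]$. This fiber maps to the hyperbolic manifold $C^l$, injectively outside the boundary, which is the preimage of the diagonals. So every nonconstant entire curve lies in the preimage of $Z$ or in the boundary of $\Mc_{g,l}$. \qed

\begin{thebibliography}{BPW22}

\bibitem[ACG11]{ACG11}
E. Arbarello, M. Cornalba, and P. A. Griffiths, \emph{Geometry of algebraic curves. II}, Grundlehren Math. Wiss., vol.~268, Springer, 2011.

\bibitem[BG26]{BG26}
B. Bakker and S. Grushevsky, \emph{The asymptotic slopes of $\overline M_g$ and $\overline A_g$}, arXiv:2612.02343.

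\bibitem[BPW22]{BPW22}
B. Berndtsson, M. P\u{a}un, and X. Wang, \emph{Algebraic fiber spaces and curvature of higher direct images}, J. Inst. Math. Jussieu \textbf{21} (2022), 973--1028.

\bibitem[Bru20]{Bru20}
Y. Brunebarbe, \emph{A strong hyperbolicity property of locally symmetric varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).

\bibitem[Cov26]{Cov26}
\emph{The covering genus of the moduli space of curves}, preprint, arXiv:2612.11623.

\bibitem[CP19]{CP19}
F. Campana and M. P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019), 1--49.

\bibitem[CRT19]{CRT19}
B. Cadorel, E. Rousseau, and B. Taji, \emph{Hyperbolicity of singular spaces}, J. \'Ec. polytech. Math. \textbf{6} (2019), 1--18.

\bibitem[CS24]{CS24}
Y.-J. Choi and G. Schumacher, \emph{Curvature of higher direct images of sheaves of twisted holomorphic forms}, arXiv:2407.04298.

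\bibitem[EH87]{EH87}
D. Eisenbud and J. Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\ge23$}, Invent. Math. \textbf{90} (1987), 359--387.

\bibitem[GG80]{GG80}
M. Green and P. Griffiths, \emph{Two applications of algebraic geometry to entire holomorphic mappings}, The Chern Symposium 1979, Springer, 1980, pp.~41--74.

\bibitem[HL10]{HL10}
D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[HM82]{HM82}
J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. \textbf{67} (1982), 23--88.

\bibitem[JZ02]{JZ02}
J. Jost and K. Zuo, \emph{Arakelov type inequalities for Hodge bundles over algebraic varieties. I}, J. Algebraic Geom. \textbf{11} (2002), 535--546.

\bibitem[Lan86]{Lan86}
S. Lang, \emph{Hyperbolic and Diophantine analysis}, Bull. Amer. Math. Soc. \textbf{14} (1986), 159--205.

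\bibitem[Mir07]{Mir07}
M. Mirzakhani, \emph{Weil-Petersson volumes and intersection theory on the moduli space of curves}, J. Amer. Math. Soc. \textbf{20} (2007), 1--23.

\bibitem[Mir13]{Mir13}
M. Mirzakhani, \emph{Growth of Weil-Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. \textbf{94} (2013), 267--300.

\bibitem[MP19]{MP19}
M. Mirzakhani and B. Petri, \emph{Lengths of closed geodesics on random surfaces of large genus}, Comment. Math. Helv. \textbf{94} (2019), 869--889.

\bibitem[MZ15]{MZ15}
M. Mirzakhani and P. Zograf, \emph{Towards large genus asymptotics of intersection numbers on moduli spaces of curves}, Geom. Funct. Anal. \textbf{25} (2015), 1258--1289.

\bibitem[Nad89]{Nad89}
A. M. Nadel, \emph{The nonexistence of certain level structures on abelian varieties over complex function fields}, Ann. of Math. \textbf{129} (1989), 161--178.

\bibitem[Pan12]{Pan12}
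R. Pandharipande, \emph{Descendent bounds for effective divisors on $\overline M_g$}, J. Algebraic Geom. \textbf{21} (2012), 299--303.

\bibitem[Rou16]{Rou16}
E. Rousseau, \emph{Hyperbolicity, automorphic forms and Siegel modular varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 249--255.

\bibitem[RT18]{RT18}
E. Rousseau and F. Touzet, \emph{Curves in Hilbert modular varieties}, Asian J. Math. \textbf{22} (2018).

\bibitem[Sch12]{Sch12}
G. Schumacher, \emph{Positivity of relative canonical bundles and applications}, Invent. Math. \textbf{190} (2012), 1--56.

\bibitem[Tai82]{Tai82}
Y.-S. Tai, \emph{On the Kodaira dimension of the moduli space of abelian varieties}, Invent. Math. \textbf{68} (1982), 425--439.

\bibitem[TY15]{TY15}
W.-K. To and S.-K. Yeung, \emph{Finsler metrics and Kobayashi hyperbolicity of the moduli spaces of canonically polarized manifolds}, Ann. of Math. \textbf{181} (2015), 547--586.

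\end{thebibliography}

\end{document}
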